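\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\F}{\mathbb F}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\NN}{\mathcal N}
\newcommand{\T}{\mathrm T}
\newcommand{\Y}{\mathrm Y}
\newcommand{\HM}{\mathrm{HM}}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ind}{\mathbf 1}
\newcommand{\cd}{\mathsf d}
\DeclareMathOperator{\dist}{dist}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{corollary}{Corollary}[theorem]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}

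\begin{document}

\title[Multiscale Zygmund sets and cubes]{Multiscale Zygmund sets, cubes, and the Littlewood--Paley property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bakas, Ciccone, Di Plinio, Fraccaroli, Parissis and Vitturi showed that the H\"ormander--Mihlin multipliers singular on a closed null set $\Xi\subset\R$ obey a modular estimate on an Orlicz space $X$, with submultiplicative Young function, exactly when $\Xi$ has the multiscale Zygmund property for $X$. We prove that this property improves itself. If it holds for one Young function that is $o(t^2)$ at infinity, then it holds for every $L^p$, $1<p\le2$, and even for $L\exp(\log^\alpha L)$ with some $\alpha<1$. No fixed $\alpha<1$ serves for all sets. The sets in question are exactly those whose dyadic discretizations contain no additive cubes of large dimension.

In particular, the Littlewood--Paley property $\LP(p)$ for one $p\ne2$ implies $\LP(p)$ for all $1<p<\infty$, which answers a question recorded by Lebedev, and Littlewood--Paley sets have a purely combinatorial description. We also remove submultiplicativity from the modular characterization and obtain matching upper and lower bounds.

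The main ingredient is an inequality comparing the $\Lambda(2h)$ constant of a set of integers with those of its coarsenings and of its intersections with its own translates.
\end{abstract}
\maketitle

\section{Introduction and main results}

Fix a nonempty closed set $\Xi\subset\R$ of measure zero, and write $\Omega_\Xi$ for the family of components of $\R\setminus\Xi$. We study the Fourier multipliers $\T_mf=(m\widehat f\,)^\vee$ whose symbols $m\in C^D(\R\setminus\Xi)$ satisfy
\[
\|m\|_{\HM(\Xi)}\coloneqq\max_{0\le j\le D}\ \sup_{\xi\notin\Xi}\ \dist(\xi,\Xi)^j|m^{(j)}(\xi)|<\infty .
\]
Here $D\ge1$ is any fixed integer. The notation $\sup_m$ always refers to the symbols with $\|m\|_{\HM(\Xi)}\le1$. The associated square function is
\[
\mathrm H_\Xi f\coloneqq\Big(\sum_{\omega\in\Omega_\Xi}|\T_{\ind_\omega}f|^2\Big)^{\frac12}.
\]
Following Sj\"ogren and Sj\"olin \cite{SS}, the set $\Xi$ has the property $\LP(p)$ if $\|\mathrm H_\Xi f\|_p$ and $\|f\|_p$ are comparable. Every $\Xi$ has $\LP(2)$. This article determines the sets for which there is any estimate beyond $L^2$. Three definitions are needed, and the first two come from \cite{BCDFPV}.

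\begin{definition}[Orlicz spaces, modular estimates]
A \emph{Young function} is a continuous, convex, strictly increasing map $\Y:[0,\infty)\to[0,\infty)$ with $\Y(0)=0$. Multiplying by a constant, we always normalize $\Y(1)=1$. The corresponding Orlicz space $X$ on $[0,1]$ has norm
\[
\|f\|_X\coloneqq\inf\Big\{s>0:\int_0^1\Y(|f|/s)\le1\Big\},
\]
and we write $\Y=\Y_X$. An operator $\T$ has the \emph{$X$-modular estimate} if
\[
|\{x\in\R:|\T f(x)|>\lambda\}|\le C\int_\R\Y_X(|f|/\lambda)
\]
for all $\lambda>0$ and all $f$ in the space $L_0^\infty(\R)$ of bounded, compactly supported functions. The best constant is $[\T]_X$.
\end{definition}

\begin{definition}[Multiscale Zygmund property]
For $\K\subset\Z$, let $\ZZ(X,\K)\in[0,\infty]$ be the best constant in
\[
\Big(\sum_{k\in\K}|\widehat f(k)|^2\Big)^{\frac12}\le\ZZ(X,\K)\|f\|_X .
\]
With $\lfloor\lambda\Xi\rfloor\coloneqq\{\lfloor\lambda\xi\rfloor:\xi\in\Xi\}$, put
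\[
\ZZ^\star(X,\Xi)\coloneqq\sup_{n\in\Z}\ZZ(X,\lfloor2^n\Xi\rfloor).
\]
The set $\Xi$ has the \emph{multiscale $\ZZ(X)$ property} when this number is finite.
\end{definition}

\begin{definition}[Cube dimension]
A \emph{$d$-cube} is a set of the form
\[
x+\{0,t_1\}+\dots+\{0,t_d\},\qquad x\in\Z,\quad t_1,\dots,t_d\in\Z\setminus\{0\}.
\]
For nonempty $E\subset\Z$, let $\cd(E)$ be the supremum of the $d\ge0$ for which $E$ contains a $d$-cube. The \emph{multiscale cube dimension} of $\Xi$ is
\[
\cd^\star(\Xi)\coloneqq\sup_{n\in\Z}\cd(\lfloor2^n\Xi\rfloor).
\]
The $2^d$ vertices of a cube are not required to be distinct. By Lemma \ref{l:cube}, this does not affect the finiteness of $\cd^\star(\Xi)$.
\end{definition}

The main theorem of \cite{BCDFPV} concerns spaces $L^2\subseteq X\subseteq L^1$ with submultiplicative Young function. It states that
\begin{equation}\label{e:old}
\frac1{C\,\Y_X(1/\ZZ^\star(X,\Xi))}\le\sup_m\,[\T_m]_X\le C\,\Y_X(\ZZ^\star(X,\Xi)).
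\end{equation}
This gives one analytic condition on $\Xi$ for each $X$. It leaves open how these conditions are related, and which sets satisfy them. Our main result is the following.

\begin{theorem}\label{t:main}
For a nonempty closed null set $\Xi\subset\R$, the following are equivalent.
\begin{itemize}
\item[1.] $\cd^\star(\Xi)<\infty$.
\item[2.] $\ZZ^\star(L^p,\Xi)<\infty$ for every $1<p\le2$.
\item[3.] $\sup_m\|\T_m\|_{L^p(\R)\to L^p(\R)}<\infty$ for every $1<p<\infty$.
\item[4.] $\Xi$ has $\LP(p)$ for every $1<p<\infty$.
\item[5.] $\Xi$ has $\LP(p)$ for some $p\in(1,\infty)\setminus\{2\}$.
\item[6.] $\sup_m[\T_m]_X<\infty$ for some $X$ with $\Y_X(t)=o(t^2)$ as $t\to\infty$.
\item[7.] $\ZZ^\star(X,\Xi)<\infty$ for some $X$ with $\Y_X(t)=o(t^2)$ as $t\to\infty$.
\end{itemize}
\end{theorem}

Thus a weak-type estimate that gains arbitrarily little over $L^2$ forces strong estimates in the whole range. The condition $o(t^2)$ cannot be relaxed to $O(t^2)$, since $X=L^2$ works for every $\Xi$.

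\subsection{Quantitative and endpoint bounds}
The substance of Theorem \ref{t:main} is the implication $1\Rightarrow2$, which holds with explicit constants.

\begin{theorem}\label{t:quant}
Suppose that $\cd^\star(\Xi)\le d$, where $d\ge1$ is an integer. Then
\[
\ZZ^\star(L^p,\Xi)\le\exp\big((20p')^{2d}\big),\qquad 1<p\le2,\quad p'=\frac p{p-1}.
\]
\end{theorem}

It follows that every Littlewood--Paley set satisfies an endpoint estimate near $L^1$.

\begin{corollary}\label{c:end}
Let $\cd^\star(\Xi)\le d$ and $1-\frac1{2d+1}<\alpha<1$. Suppose that for some $c>0$
\[
\Y_X(t)\ge ct^2\quad(0\le t\le1),\qquad \Y_X(t)\ge ct\exp(\log^\alpha t)\quad(t\ge1).
\]
Then $\ZZ^\star(X,\Xi)$ and $\sup_m[\T_m]_X$ are bounded in terms of $d,\alpha,c$.
\end{corollary}

For example, when $X=L^p\log^sL$ with $1<p<2$ and $s\ge0$, the quantities in \eqref{e:old} are finite if and only if $\cd^\star(\Xi)<\infty$. Theorem \ref{t:quant} also limits the size of $\Xi$.

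\begin{corollary}\label{c:thin}
Let $\cd^\star(\Xi)\le d$. For every bounded interval $I$ and $0<\delta\le|I|/2$, the set $\Xi\cap I$ can be covered by at most
\[
\exp\Big(C_d\big(\log(|I|/\delta)\big)^{1-\frac1{2d+1}}\Big)
\]
intervals of length $\delta$. In particular, a set with $\LP(p)$ for some $p\ne2$ has Hausdorff and Assouad dimension zero.
\end{corollary}

For lacunary sets of finite order the endpoint spaces have the form $L\log^sL$; see \cite{TW,BCPV,BCDFPV}. In general, the scale of spaces in Corollary \ref{c:end} is the correct one.

\begin{theorem}\label{t:ex}
For each integer $d\ge2$ there is a compact null set $\Xi_d$ with $\cd^\star(\Xi_d)\le d$ and the following property. If $0<\alpha<1-\frac1d$ and $\Y_X(t)=O(t\exp(\log^\alpha t))$ as $t\to\infty$, then $\ZZ^\star(X,\Xi_d)=\infty$ and $\sup_m[\T_m]_X=\infty$.
\end{theorem}

The critical exponent $\alpha$ for the class $\cd^\star\le d$ therefore lies between $1-\frac1d$ and $1-\frac1{2d+1}$. We do not determine its exact value.

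\subsection{General Young functions}
The statements above do not assume submultiplicativity, so they require a version of \eqref{e:old} without it. Matching bounds appear once the constant is moved inside the level set. Let $\{\T\}_X$ be the least $A$ such that
\[
|\{|\T f|>A\lambda\}|\le\int_\R\Y_X(|f|/\lambda),\qquad f\in L_0^\infty(\R),\quad\lambda>0.
\]
Convexity gives
\begin{equation}\label{e:twonorms}
\{\T\}_X\le\max(1,[\T]_X).
\end{equation}

\begin{theorem}\label{t:mod}
For every Young function,
\begin{equation}\label{e:lower}
\ZZ^\star(X,\Xi)\lesssim\sup_m\,\{\T_m\}_X .
\end{equation}
If $\Y_X(t)\ge\kappa t^2$ on $[0,1]$ for some $\kappa>0$, then also
\begin{equation}\label{e:upper}
\sup_m\,\{\T_m\}_X\lesssim\kappa^{-1}\ZZ^\star(X,\Xi),\qquad
\sup_m\,[\T_m]_X\lesssim\kappa^{-1}\ZZ^\star(X,\Xi)^2 .
\end{equation}
The implied constant in \eqref{e:lower} depends only on $D$, and those in \eqref{e:upper} are absolute.
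\end{theorem}

If $\Y_X$ is submultiplicative and $L^2\subseteq X$, then $\Y_X(t)\gtrsim1/\Y_X(1/t)\gtrsim t^2$ on $(0,1]$, and $1/\Y_X(1/\{\T\}_X)\lesssim[\T]_X\lesssim\Y_X(\{\T\}_X)$, with constants depending on $\Y_X$. Hence Theorem \ref{t:mod} contains \eqref{e:old}.

\subsection{Relation with earlier work}

\begin{remark}[The Littlewood--Paley property]
Lebedev \cite[final Remark]{Leb} records as open the question whether a set can have $\LP(p)$ for some $p\ne2$ but not for all $p$. Theorem \ref{t:main} shows that it cannot. For $1<p<2$, he proves that $\LP(p)$ sets have Hausdorff dimension at most $2/p'$, and asks whether the underlying covering estimate is sharp. By Corollary \ref{c:thin} it is not.

The link with the multiscale Zygmund property is due to \cite[Theorem F]{BCDFPV}. There, $\LP(p)$ on an open interval of exponents is characterized by the finiteness of $\ZZ^\star(L^p,\Xi)$ on the corresponding interval. In particular, the equivalence of 2, 3 and 4 in Theorem \ref{t:main} is known from \cite{BCDFPV,SS}.
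\end{remark}

\begin{remark}[Cubes and $\Lambda(q)$ sets]
Cubes, also called parallelepipeds, are a classical obstruction. Work of Miheev, of Fournier and Pigno, and of Hare shows that $\Lambda(q)$ sets contain no cubes of large dimension; see \cite{FP,Ha}. For $\LP(p)$ sets, see \cite{SS,HK1} and \cite[Lemma 4]{Leb}. The implication $7\Rightarrow1$ is a version of these results. What is new here is that the absence of large cubes at all scales is sufficient.

The use of all scales is essential. Bourgain \cite{Bou} constructed, for each $q>2$, a $\Lambda(q)$ set that is not $\Lambda(q+\varepsilon)$ for any $\varepsilon>0$. Hare and Klemes \cite{HK1} found Sidon sets that are not Littlewood--Paley sets.
\end{remark}

\begin{remark}[Sufficient conditions]
Known Littlewood--Paley sets include the lacunary sets of finite order \cite{SS} and the examples of Hare and Klemes \cite{HK2,HK3}. Very recently Kr\'ol \cite{Kr}, using \cite{BCDFPV}, proved the Littlewood--Paley property for every partition with a bounded number of lengths in each range $[\ell,2\ell)$. This settled a conjecture of \cite{HK3}. His condition characterizes the families of lengths all of whose rearrangements have the property, whereas Theorem \ref{t:main} characterizes the individual sets. Remark \ref{r:krol} checks that his condition implies $\cd^\star(\Xi)<\infty$.
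\end{remark}

\subsection*{Structure of the article}
Section \ref{s:not} fixes notation and proves two elementary lemmas. Section \ref{s:rel} contains the main new estimate, Proposition \ref{p:key}. It is iterated in Section \ref{s:quant} to give Theorem \ref{t:quant} and its corollaries. Theorem \ref{t:ex} is proved in Section \ref{s:ex}. Section \ref{s:mod} proves Theorem \ref{t:mod} and does not depend on the results of Sections \ref{s:not}--\ref{s:ex}. The proof of Theorem \ref{t:main} is assembled in Section \ref{s:main}.

\section{Notation and background material}\label{s:not}

\subsection{Notation}
We write $e(\theta)=\exp(2\pi i\theta)$ and $\widehat f(\xi)=\int f(x)e(-x\xi)\dd x$. For $q\ge2$ and $E\subset\Z$, let $\Lambda_q(E)$ be the best constant in
\[
\Big\|\sum_{x\in E}a_xe(x\,\cdot)\Big\|_{L^q(0,1)}\le\Lambda_q(E)\|a\|_{\ell^2},
\]
where $a$ is finitely supported, and put $\Lambda_q(\varnothing)=0$. This constant is nondecreasing in $q$ and in $E$. For nonempty $E$ it lies between $1$ and $(\#E)^{1/2}$. By duality,
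\begin{equation}\label{e:dual}
\ZZ(L^p,E)=\Lambda_{p'}(E),\qquad 1<p\le2 .
\end{equation}

\subsection{Two test functions}
Both of the following lemmas are of a standard type.

\begin{lemma}\label{l:cube}
If $\cd(E)\ge3^k$, then $E$ contains a $k$-cube whose generators satisfy
\begin{equation}\label{e:lac}
T_j>2(T_1+\dots+T_{j-1}),\qquad 1\le j\le k .
\end{equation}
Moreover, some trigonometric polynomial $F$ with spectrum in $E$ has $\|F\|_2=1$ and $\|F\|_1\le(23/24)^k$.
\end{lemma}

\begin{proof}
Take a $3^k$-cube in $E$. After a change of base point its generators are positive. Arrange them in nondecreasing order, and let $T_1,\dots,T_k$ be the sums of consecutive blocks of $1,3,\dots,3^{k-1}$ generators. The $j$th block is preceded by $(3^{j-1}-1)/2$ generators, which gives \eqref{e:lac}.

If $x$ is the base point, set $F(\theta)=2^{-k/2}e(x\theta)\prod_j(1+e(T_j\theta))$. Its $2^k$ frequencies are distinct, so $\|F\|_2=1$. Since $\sqrt{1+u}\le1+\frac u2-\frac{u^2}{12}$ on $[-1,1]$, we have
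\[
|F(\theta)|\le\prod_{j=1}^kP(T_j\theta),\qquad P(\theta)\coloneqq1+\tfrac12\cos2\pi\theta-\tfrac1{12}\cos^22\pi\theta .
\]
The polynomial $P$ has degree $2$ and mean $23/24$. By \eqref{e:lac}, the equation $\sum n_jT_j=0$ has no nonzero integer solution with all $|n_j|\le2$. Hence the product has mean $(23/24)^k$.
\end{proof}

\begin{lemma}\label{l:count}
If $\K$ is contained in a set of $N$ consecutive integers, then
\[
(\#\K)^{\frac12}\le2\,\ZZ(X,\K)\,\|f_N\|_X,\qquad f_N\coloneqq8N\ind_{[0,1/(8N)]}.
\]
Also $\|f_N\|_X\le\Y_X(8N)/(8N)$.
\end{lemma}

\begin{proof}
Translating $\K$ does not change $\ZZ(X,\K)$, so assume $\K\subset[0,N)$. Then $\operatorname{Re}\widehat{f_N}\ge\frac12$ on $\K$, and the first claim follows. With $s=\Y_X(8N)/(8N)\ge1$, convexity gives $\int\Y_X(f_N/s)\le s^{-1}\int\Y_X(f_N)=1$.
\end{proof}

\section{Flexible and rigid relations}\label{s:rel}

Throughout this section $r=2h\ge4$ is an even integer and $E\subset\Z$ is finite and nonempty. Put
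\[
\Lambda\coloneqq\Lambda_r(E),\qquad
\Lambda_\star\coloneqq\sup_{n\ge0}\Lambda_r(\lfloor2^{-n}E\rfloor),\qquad
\Lambda_\cap\coloneqq\sup_{t\in\Z\setminus\{0\}}\Lambda_r(E\cap(E-t)).
\]

\begin{proposition}\label{p:key}
For every integer $L\ge2$,
\[
\Lambda^r\le100\,r^3L^{-\frac12}\Lambda_\star^r+L^{12r}(1+\Lambda_\cap)\Lambda^{r-1}.
\]
\end{proposition}

As in Rudin \cite{Rud}, we estimate $\Lambda$ by counting additive relations. A model case explains the plan. Suppose that the coefficients are equal, and that each dyadic interval of length $2^n$ meeting $E$ contains exactly $M$ points of $E$. Group the relations according to the intervals containing their entries.

If no two relations in a group share $h-1$ entries, then the group has at most $M^{h-1}$ members. This is the Singleton bound of coding theory \cite{Sin}. The corresponding relation in $\lfloor2^{-n}E\rfloor$ has $M^h$ times the weight of one member, so such groups contribute $O(r\Lambda_\star^r/M)$.

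If two relations do share $h-1$ entries, then they differ by some $t\ne0$ in another entry, which therefore lies in $E\cap(E-t)$. The remaining $h$ entries determine $t$ up to $M^h$ choices. This permits a summation over $t$ by Cauchy--Schwarz, with a loss independent of $\#E$.

For general coefficients no single scale $n$ will do, and the first task is to select boundedly many.

\subsection{Relations and their weights}
Let $a_x>0$ for $x\in E$, with $\sum a_x^2=1$, and let $F=\sum a_xe(x\,\cdot)$. Put $\sigma_i=1$ for $1\le i\le h$ and $\sigma_i=-1$ for $h<i\le r$. A \emph{relation} is a tuple $\mathbf x\in E^r$ with $\sum_i\sigma_ix_i=0$. Its \emph{weight} is $\prod_ia_{x_i}$, and the weight of a set of relations is the sum of their weights. The set of all relations has weight $\|F\|_r^r$.

This expansion shows that replacing complex coefficients by their moduli does not decrease the $L^r$ norm. By continuity, it is therefore enough to bound $\|F\|_r^r$ for positive coefficients as above. Fix the parameters
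\[
M\coloneqq L^3,\qquad R\coloneqq(2M)^r\le L^{4r}.
\]
Let $\mu(A)=\sum_{x\in A\cap E}a_x^2$. A \emph{cell of level $n$} is an interval $[2^nk,2^n(k+1))$ with $k\in\Z$, and $Q_n(x)$ is the cell of level $n$ containing $x$. For $n\ge1$ and $S\ge1$ define the set of heavy points
\[
H_n(S)\coloneqq\{x\in E:\ Sa_x^2>\mu(Q_{n-1}(x))\}.
\]
Every cell $Q$ of level $n$ is the union of two cells of level $n-1$. Hence
\begin{equation}\label{e:heavy}
\#(Q\cap H_n(S))\le2S,\qquad\sum_{x\in Q\cap H_n(S)}a_x\le\sqrt{2S\mu(Q)} .
\end{equation}

\subsection{Selection of scales}
A relation $\mathbf x$ is \emph{adapted to the level $n\ge1$} if
\begin{itemize}
\item[(a)] $Ma_{x_i}^2\le\mu(Q_n(x_i))$ for at least one index $i$;
\item[(b)] $x_i\in H_n(M)$ for all but at most two indices $i$.
\end{itemize}

\begin{lemma}\label{l:scales}
There is a set $\mathcal C$ of at most $2L$ positive integers such that the relations adapted to no level in $\mathcal C$ have weight at most $L^{2r}+r^3L^{-1/2}\Lambda^r$.
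\end{lemma}

\begin{proof}
Let $\nu(x)$ be the least $n\ge0$ with $\mu(Q_n(x))\ge Ma_x^2$, and let $\nu(x)=\infty$ if there is none. Then $\nu(x)\ge1$, and for $n\ge1$
\begin{equation}\label{e:nu}
\nu(x)\le n\implies Ma_x^2\le\mu(Q_n(x)),\qquad \nu(x)\ge n\implies x\in H_n(M).
\end{equation}
For large $n$ only two cells of level $n$ can meet $E$, so at most $2M$ points have $\nu=\infty$. The relations all of whose entries have $\nu=\infty$ thus have weight at most $(2M)^h\le L^{2r}$. Discard them.

Choose $n_0\ge1$ at least as large as every finite value of $\nu$. For a set $B$ of integers put $E_B=\{x\in E:\nu(x)\in B\}$. Partition $\{1,\dots,n_0\}$ into consecutive intervals, called bins, as follows. If $n$ is the first unused integer, the next bin is the longest interval $B\subset\{n,\dots,n_0\}$ starting at $n$ with $\mu(E_B)\le1/L$. If there is no such interval, the next bin is $\{n\}$. Two consecutive bins $B,B'$ satisfy $\mu(E_{B\cup B'})>1/L$, so there are at most $2L$ bins. Let $\mathcal C$ consist of their largest elements.

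Next discard the relations that have at least three entries in one set $E_B$, where $B$ is a bin with more than one element. Such bins satisfy $\mu(E_B)\le1/L$. Let $F_B$ be the part of $F$ with frequencies in $E_B$. By H\"older's inequality, the weight discarded is at most
\[
r^3\sum_B\|F_B\|_r^3\|F\|_r^{r-3}\le r^3\Lambda^r\sum_B\mu(E_B)^{\frac32}\le r^3L^{-\frac12}\Lambda^r .
\]

For a remaining relation $\mathbf x$, let $B$ be the bin containing $\min_i\nu(x_i)$, and let $n=\max B$. Then (a) holds by \eqref{e:nu}. If $B=\{n\}$, all entries have $\nu\ge n$. Otherwise at most two entries have $\nu\le n$. In both cases (b) follows from \eqref{e:nu}.
\end{proof}

\subsection{Flexible relations}
Divide $E$ into the \emph{size classes} $\{x\in E:2^{-k-1}<a_x\le2^{-k}\}$, $k\ge0$. To each $x\in E$ we attach two lists of neighbors. The short list is
\[
\NN(x)\coloneqq\{x\}\cup\bigcup_{n\in\mathcal C}\big(Q_n(x)\cap H_n(M)\big).
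\]
The long list $\NN^+(x)$ consists of $x$, the sets $Q_n(x)\cap H_n(R)$ for $n\in\mathcal C$, and the $R$ nearest points on each side of $x$ in its size class. If a side has fewer than $R$ such points, we take all of them. Then $\NN(x)\subset\NN^+(x)\subset E$, and \eqref{e:heavy} gives
\begin{equation}\label{e:lists}
\#\NN(x)\le5LM\le L^7,\qquad\#\NN^+(x)\le7LR\le L^{5r}.
\end{equation}

A tuple $(x_j')$ is a \emph{modification} of a tuple $(x_j)$ of points of $E$ if $x_j'\in\NN^+(x_j)$ for all $j$, and $x_j'\in\NN(x_j)$ for all but at most two $j$. By \eqref{e:lists}, the number of modifications of an $h$-tuple is at most
\begin{equation}\label{e:mods}
h^2L^{10r}L^{7h}\le L^{15r}.
\end{equation}

\begin{definition}
A relation $\mathbf x$ is \emph{flexible} if it has a modification $\mathbf x'\ne\mathbf x$ that is also a relation and agrees with $\mathbf x$ in at least $h-1$ coordinates. Otherwise $\mathbf x$ is \emph{rigid}.
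\end{definition}

\begin{lemma}\label{l:flex}
The flexible relations have weight at most $L^{12r}\Lambda_\cap\Lambda^{r-1}$.
\end{lemma}

\begin{proof}
Given $\mathbf x$ and $\mathbf x'$ as in the definition, choose a partition
\[
\{1,\dots,r\}=\{i\}\sqcup J\sqcup J',\qquad\#J=h-1,\quad\#J'=h,
\]
such that $t\coloneqq x_i'-x_i\ne0$ and $x_j'=x_j$ for $j\in J$. There are at most $r2^r\le L^{2r}$ partitions. We fix one, and estimate the weight $W$ of the flexible relations for which it can be chosen.

First, $x_i$ belongs to
\[
E_t\coloneqq\{x\in E:x+t\in\NN^+(x)\}\subset E\cap(E-t),
\]
and $\sum_{t\ne0}\mu(E_t)\le L^{5r}$ by \eqref{e:lists}. Second, subtracting the two relations gives
\[
t=-\sigma_i\sum_{j\in J'}\sigma_j(x_j'-x_j).
\]
For $\mathbf y\in E^{J'}$, let $\Delta(\mathbf y)$ be the set of numbers $-\sigma_i\sum_{j\in J'}\sigma_j(y_j'-y_j)$, where $\mathbf y'$ runs over the modifications of $\mathbf y$. Then $t\in\Delta((x_j)_{j\in J'})$, and $\#\Delta(\mathbf y)\le L^{15r}$ by \eqref{e:mods}.

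For $s\in\Z$ and $t\ne0$ define
\[
U_t(s)\coloneqq\sum_{\substack{x\in E_t,\ \mathbf z\in E^J\\ \sigma_ix+\sum_J\sigma_jz_j=s}}a_x\prod_{j\in J}a_{z_j},
\qquad
V_t(s)\coloneqq\sum_{\substack{\mathbf y\in E^{J'},\ t\in\Delta(\mathbf y)\\ \sum_{J'}\sigma_jy_j=-s}}\ \prod_{j\in J'}a_{y_j}.
\]
Define $V(s)$ like $V_t(s)$, but without the condition $t\in\Delta(\mathbf y)$. The two observations above show that
\[
W\le\sum_{t\ne0}\sum_sU_t(s)V_t(s).
\]

Let $F_t$ be the part of $F$ with frequencies in $E_t$. The numbers $U_t(s)$ are the Fourier coefficients of a product of one factor $F_t$ or $\overline{F_t}$ and $h-1$ factors $F$ or $\overline F$. Plancherel's theorem and H\"older's inequality give
\[
\sum_{t,s}U_t(s)^2\le\sum_t\|F_t\|_r^2\|F\|_r^{r-2}\le\Lambda_\cap^2\Lambda^{r-2}\sum_t\mu(E_t)\le L^{5r}\Lambda_\cap^2\Lambda^{r-2}.
\]
Since $0\le V_t\le V$ and $\sum_tV_t\le L^{15r}V$, we also have
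\[
\sum_{t,s}V_t(s)^2\le L^{15r}\sum_sV(s)^2=L^{15r}\|F\|_r^r\le L^{15r}\Lambda^r .
\]
By Cauchy--Schwarz, $W\le L^{10r}\Lambda_\cap\Lambda^{r-1}$. Summing over the partitions proves the lemma.
\end{proof}

\subsection{Rigid relations}
The two exceptional entries allowed by (b) may lie in cells with many light points. They are handled by the following estimate, which uses the order of the real line.

\begin{lemma}\label{l:pairs}
Let $Q,Q'$ be cells meeting $E$, and let $\mathcal P\subset(Q\cap E)\times(Q'\cap E)$. Assume that
\begin{itemize}
\item[i.] $\mathcal P$ lies on a line $v=u+c$ or on a line $v=-u+c$;
\item[ii.] $Ra_u^2\le\mu(Q)$ whenever $(u,v)\in\mathcal P$;
\item[iii.] no distinct $(u,v),(u',v')\in\mathcal P$ satisfy both $u'\in\NN^+(u)$ and $v'\in\NN^+(v)$.
\end{itemize}
Then $\sum_{(u,v)\in\mathcal P}a_ua_v\le60R^{-1/2}\sqrt{\mu(Q)\mu(Q')}$.
\end{lemma}

\begin{proof}
Put $\delta=R^{-1/2}$, $b_u=a_u/\sqrt{\mu(Q)}$ and $b_v'=a_v/\sqrt{\mu(Q')}$. By i, each $u$ and each $v$ occurs in at most one pair. Hence the pairs with $b_v'\le\delta b_u$ or $b_u\le\delta b_v'$ contribute at most $2\delta$ to $\sum b_ub_v'$. Remove these pairs.

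Let $A_k$ and $A_l'$ be the parts of the $k$th and $l$th size classes in $Q$ and $Q'$ respectively. Put $\beta_k=2^{-k}/\sqrt{\mu(Q)}$ and $\beta_l'=2^{-l}/\sqrt{\mu(Q')}$, so that
\[
\sum_k\beta_k^2\,\#A_k\le4,\qquad\sum_l(\beta_l')^2\,\#A_l'\le4 .
\]
If a remaining pair lies in $A_k\times A_l'$, then
\begin{equation}\label{e:kl}
\beta_k\le2\delta,\qquad\delta/2\le\beta_l'/\beta_k\le2/\delta,
\end{equation}
where the first bound comes from ii.

List the pairs in $A_k\times A_l'$ by increasing $u$. By i, the entries $v$ are then monotone. By iii, the passage from one pair to the next moves more than $R$ places in $A_k$ or more than $R$ places in $A_l'$. So there are at most $1+(\#A_k+\#A_l')/R$ such pairs.

Under \eqref{e:kl}, the sum of $\beta_l'$ for fixed $k$ is at most $4\beta_k/\delta$, and the sum of $\beta_k$ for fixed $l$ is at most $4\beta_l'/\delta$. The remaining pairs therefore contribute at most
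\[
\frac4\delta\Big(\sum_{\beta_k\le2\delta}\beta_k^2+\frac1R\sum_k\beta_k^2\,\#A_k+\frac1R\sum_l(\beta_l')^2\,\#A_l'\Big)
\le\frac4\delta\Big(\frac{16}3+8\Big)\delta^2\le54\delta .\qedhere
\]
\end{proof}

\begin{lemma}\label{l:rigid}
For each $n\in\mathcal C$, the rigid relations adapted to $n$ have weight at most $31r^3M^{-1/2}\Lambda_\star^r$.
\end{lemma}

\begin{proof}
Fix cells $Q_1,\dots,Q_r$ of level $n$, and put $\Pi=\prod_l\mu(Q_l)^{1/2}$. Consider the rigid relations adapted to $n$ that lie in $Q_1\times\dots\times Q_r$. They are of two types.

\emph{Type I: all entries belong to $H_n(R)$.} Fix an index $i$, and let $\mathcal A$ be the set of relations of this type that satisfy (a) with this index. By (b) and the definition of the lists, every member of $\mathcal A$ is a modification of every other member. Since they are rigid, two members that agree in $h-1$ coordinates are equal.

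Split the indices other than $i$ into sets $J$ and $J'$ of sizes $h-1$ and $h$. The projections onto the coordinates in $J$ and in $J'$ are both injective on $\mathcal A$. By (a) and Cauchy--Schwarz, the weight of $\mathcal A$ is at most
\[
\Big(\frac{\mu(Q_i)}M\Big)^{\frac12}
\Big(\sum_{\mathbf x\in\mathcal A}\prod_{l\in J}a_{x_l}^2\Big)^{\frac12}
\Big(\sum_{\mathbf x\in\mathcal A}\prod_{l\in J'}a_{x_l}^2\Big)^{\frac12}
\le M^{-\frac12}\Pi .
\]
Summing over $i$, the relations of type I have weight at most $rM^{-1/2}\Pi$.

\emph{Type II: some entry $x_i$ is not in $H_n(R)$.} Then $Ra_{x_i}^2\le\mu(Q_i)$ and $x_i\notin H_n(M)$. By (b) there is $j\ne i$ such that $x_l\in H_n(M)$ for all $l\ne i,j$.

Fix $i$, $j$ and these $r-2$ entries $x_l$. The resulting pairs $(x_i,x_j)$ satisfy hypotheses i and ii of Lemma \ref{l:pairs}. They satisfy iii by rigidity, because $r-2\ge h-1$. Apply the lemma, sum over the fixed entries using \eqref{e:heavy}, and then sum over $i,j$. The relations of type II have weight at most
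\[
r^2\cdot60R^{-\frac12}(2M)^{h-1}\Pi=30r^2M^{-1}\Pi .
\]

The two types together have weight at most $31r^2M^{-1/2}\Pi$, and it remains to sum over the cells. Write $Q_l=[2^nk_l,2^n(k_l+1))$. If $Q_1\times\dots\times Q_r$ contains a relation, then $|\sum_l\sigma_lk_l|<h$. The polynomial
\[
G\coloneqq\sum_k\mu\big([2^nk,2^n(k+1))\big)^{\frac12}e(k\,\cdot)
\]
has spectrum in $\lfloor2^{-n}E\rfloor$ and $\|G\|_2=1$. For each integer $c$, the sum of $\Pi$ over the tuples with $\sum_l\sigma_lk_l=c$ is a Fourier coefficient of $|G|^r$. It is therefore at most $\|G\|_r^r\le\Lambda_\star^r$. There are fewer than $r$ integers with $|c|<h$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:key}]
Every relation is adapted to no level in $\mathcal C$, or is flexible, or is rigid and adapted to some level in $\mathcal C$. Lemmas \ref{l:scales}, \ref{l:flex} and \ref{l:rigid} give
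\[
\|F\|_r^r\le L^{2r}+r^3L^{-\frac12}\Lambda^r+L^{12r}\Lambda_\cap\Lambda^{r-1}+62r^3LM^{-\frac12}\Lambda_\star^r .
\]
Now use $M=L^3$ and $1\le\Lambda\le\Lambda_\star$, and take the supremum over the coefficients.
\end{proof}

\section{Proof of Theorem \ref{t:quant} and its corollaries}\label{s:quant}

\subsection{Proof of Theorem \ref{t:quant}}
We use the induction familiar from Szemer\'edi's cube lemma \cite{Sz}: if $t\ne0$ and $E\cap(E-t)$ contains a $j$-cube, then $E$ contains a $(j+1)$-cube.

Let $r\ge4$ be even, let $n\in\Z$, and let $E_0\subset\lfloor2^n\Xi\rfloor$ be finite and nonempty. Let $\mathcal F$ be the family of all nonempty subsets of the sets $\lfloor2^{-k}E_0\rfloor$, $k\ge0$. We have $\lfloor2^{-k}\lfloor y\rfloor\rfloor=\lfloor2^{-k}y\rfloor$ for $k\ge0$. Hence $\mathcal F$ is closed under the maps $E\mapsto\lfloor2^{-k}E\rfloor$, and $\cd(E)\le d$ for all $E\in\mathcal F$. Define
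\[
K_j\coloneqq\sup\{\Lambda_r(E):E\in\mathcal F,\ \cd(E)\le j\},\qquad0\le j\le d .
\]
Sets with $\cd(E)=0$ are singletons, so
\[
1=K_0\le K_1\le\dots\le K_d\le(\#E_0)^{\frac12}<\infty .
\]

Let $1\le j\le d$. If $E\in\mathcal F$ and $\cd(E)\le j$, then $\Lambda_\star\le K_d$ and $\Lambda_\cap\le K_{j-1}$. Proposition \ref{p:key} thus gives
\begin{equation}\label{e:rec}
K_j^r\le100r^3L^{-\frac12}K_d^r+2L^{12r}K_{j-1}K_j^{r-1}
\end{equation}
for every integer $L\ge2$. Put $u_j=K_d/K_j\ge1$, and choose an integer $L$ with
\[
(11u_j)^{2r}\le L\le(12u_j)^{2r}.
\]
Since $200r^3\le11^r$ for $r\ge4$, the first term on the right of \eqref{e:rec} is at most $K_j^r/2$. Hence $K_j\le4L^{12r}K_{j-1}$, and so
\[
12u_{j-1}\le4(12u_j)^{24r^2+1}\le(12u_j)^{25r^2}.
\]
We have $u_d=1$ and $u_0=K_d$. Iterating,
\[
\log\Lambda_r(E_0)\le\log K_d\le(25r^2)^d\log12\le3(5r)^{2d}.
\]
This bound depends on neither $n$ nor $E_0$. Given $1<p\le2$, choose an even $r$ with $\max(4,p')\le r\le2p'$. Then $3(5r)^{2d}\le(20p')^{2d}$, and \eqref{e:dual} completes the proof.\qed

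\subsection{Proof of Corollary \ref{c:end}}
By Theorem \ref{t:mod} it suffices to bound $\ZZ(X,\K)$ for $\K=\lfloor2^n\Xi\rfloor$. Let $\int_0^1\Y_X(|f|)\le1$. Write $f=\sum_{j\ge0}f_j$, where $f_0$ is the part of $f$ with $|f|\le1$ and $f_j$, $j\ge1$, is the part with $\exp(j-1)<|f|\le\exp(j)$. Plancherel's theorem gives $\|\widehat{f_0}\|_{\ell^2(\K)}\le1$. For $j\ge1$,
\[
\|f_j\|_1\le\min\big(1,c^{-1}\exp(-(j-1)^\alpha)\big).
\]
Choose $p$ with $p'=2j^{1/(2d+1)}$. Then $\|f_j\|_p\le\|f_j\|_1^{1/2}\exp(j/p')$, and Theorem \ref{t:quant} yields
\[
\|\widehat{f_j}\|_{\ell^2(\K)}\le c^{-\frac12}\exp\Big(C_d\,j^{\frac{2d}{2d+1}}-\tfrac12(j-1)^\alpha\Big).
\]
This is summable in $j$ because $\alpha>\frac{2d}{2d+1}$.\qed

\subsection{Proof of Corollary \ref{c:thin}}
Choose $n$ with $\delta/2<2^{-n}\le\delta$, and let $\K=\lfloor2^n(\Xi\cap I)\rfloor$. Then $\#\K$ intervals of length $\delta$ cover $\Xi\cap I$, and $\K$ lies in a set of $N\le3|I|/\delta$ consecutive integers. Lemma \ref{l:count} with $X=L^p$ and Theorem \ref{t:quant} give
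\[
(\#\K)^{\frac12}\le2(8N)^{1/p'}\exp\big((20p')^{2d}\big).
\]
The choice $p'=2(\log8N)^{1/(2d+1)}$ proves the covering bound. That bound is $O_{d,\varepsilon}((|I|/\delta)^\varepsilon)$ for every $\varepsilon>0$, so the last assertion follows from the implication $5\Rightarrow1$ of Theorem \ref{t:main}.\qed

\section{Proof of Theorem \ref{t:ex}}\label{s:ex}

The digits of the points of $\Xi_d$ will form a random linear tree code, in the spirit of Schulman \cite{Sch}, with rate tending to zero.

\subsection{The code}
Let $\gamma=1/(d-1)$. For a large constant $A$, put $b_i=\lceil Ai^\gamma\rceil$ and $s_n=b_1+\dots+b_n$, with $s_0=0$. Let $G_i:\F_2^i\to\F_2^{b_i}$, $i\ge1$, be independent, uniformly distributed linear maps. For a finite or infinite binary word $u$, write $u|_i=(u_1,\dots,u_i)$, and let $c(u)$ be the concatenation
\[
c(u)\coloneqq\big(G_1(u|_1),G_2(u|_2),\dots\big).
\]
Thus $c$ maps $\F_2^n$ linearly into $\F_2^{s_n}$. For nonzero $u\in\F_2^n$, let $\ell(u)\in\{1,\dots,n\}$ be the number of indices $i\le n$ with $u|_i\ne0$.

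\begin{lemma}\label{l:code}
If $A$ is large enough in terms of $d$, the maps $G_i$ can be chosen so that the following holds for all $n\ge1$. Whenever $u,v\in\F_2^n$ are nonzero, possibly equal, and $\ell(v)\le\ell(u)\le n^\gamma\ell(v)$, the supports of $c(u)$ and $c(v)$ intersect.
\end{lemma}

\begin{proof}
Fix $n$ and $\ell=\ell(v)$. There are at most $4^{\ell n^\gamma}$ pairs $(u,v)$ to consider. For $n-\ell<i\le n$, both $u|_i$ and $v|_i$ are nonzero. Each coordinate of $G_i$ therefore takes the value $1$ on both with probability at least $\frac14$, and these events are independent. The number of these coordinates is
\[
\sum_{n-\ell<i\le n}b_i\ge\frac\ell n\sum_{i\le n}Ai^\gamma\ge\frac A2\,\ell n^\gamma .
\]
The probability that the conclusion fails is thus at most
\[
\sum_{n,\ell\ge1}\big(4(3/4)^{A/2}\big)^{\ell n^\gamma},
\]
which is less than $1$ for large $A$.
\end{proof}

Fix such maps. The case $u=v$ shows that $c$ is injective on each $\F_2^n$.

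\subsection{The set}
Regard the coordinates of $c(u)$ as the integers $0$ and $1$, and define
\[
\Xi_d\coloneqq\Big\{\sum_{j\ge1}c(u)_j4^{-j}:u\in\F_2^{\mathbb N}\Big\}\subset[0,\tfrac13].
\]
This is a compact null set. For $s\ge0$, the set $\lfloor4^s\Xi_d\rfloor$ consists of the integers whose $s$ digits in base $4$ are the first $s$ coordinates of some $c(u)$. Moreover $\lfloor2\cdot4^s\Xi_d\rfloor=2\lfloor4^s\Xi_d\rfloor$, and $\lfloor2^j\Xi_d\rfloor=\{0\}$ for $j\le0$. To prove $\cd^\star(\Xi_d)\le d$, it is therefore enough to consider a $k$-cube in $\lfloor4^s\Xi_d\rfloor$.

Let $x$ be its base point and $t_1,\dots,t_k$ its generators. Let $w_i\in\F_2^s$ be the indicator of the positions where the digits of $x+t_i$ and $x$ differ. Then $w_i\ne0$. For $i\ne j$, the identity
\[
(x+t_i)+(x+t_j)=x+(x+t_i+t_j)
\]
involves no carries, so it holds digit by digit. If $w_i$ and $w_j$ both equalled $1$ at some position, the digit of $x+t_i+t_j$ there would be $2$ or $-1$. Hence the $w_i$ have pairwise disjoint supports.

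Choose $n$ with $s_n\le s<s_{n+1}$. By linearity, $w_i$ is an initial segment of $c(u^i)$ for some $u^i\in\F_2^{n+1}$. The words $u^i$ are nonzero and distinct, so at most one of them has $u^i|_n=0$. Let $\ell_1\le\dots\le\ell_{k'}$ be the numbers $\ell(u^i|_n)$ for the others, where $k'\ge k-1$. Lemma \ref{l:code} gives $\ell_{j+1}>n^\gamma\ell_j$. If $k'\ge d$, then $n\ge\ell_d>n^{\gamma(d-1)}=n$, which is absurd. Hence $k\le d$.

Finally, $\K=\lfloor4^{s_n}\Xi_d\rfloor$ has $2^n$ elements and lies in $[0,4^{s_n})$, where $s_n=O(n^{d/(d-1)})$. If $\Y_X(t)=O(t\exp(\log^\alpha t))$, then Lemma \ref{l:count} gives
\[
\ZZ^\star(X,\Xi_d)\ge2^{n/2}\exp\big(-Cn^{\alpha d/(d-1)}\big),\qquad n\ge1,
\]
with $C$ independent of $n$. The right side is unbounded when $\alpha<1-\frac1d$. By \eqref{e:twonorms} and \eqref{e:lower}, we also get $\sup_m[\T_m]_X=\infty$.\qed

\section{Proof of Theorem \ref{t:mod}}\label{s:mod}

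Write $\Y=\Y_X$ and $Z=\ZZ^\star(X,\Xi)$. Testing on one character shows that $Z\ge1$. All the quantities in the theorem are unchanged when $\Xi$ is replaced by $2^n\Xi$.

\subsection{A local decomposition}
For the upper bounds, assume $Z<\infty$ and $\|m\|_{\HM(\Xi)}\le1$. We use a multi-frequency Calder\'on--Zygmund decomposition. The method goes back to Nazarov, Oberlin and Thiele \cite{NOT}, and it was combined with Zygmund-type inequalities in \cite{BCPV,BCDFPV}. The next lemma takes the place of the projection lemma of \cite{BCDFPV}. For an interval $I$ with center $c_I$, let $\rho_I(x)=1+|x-c_I|/|I|$, and let $2I$ be the concentric interval of twice the length.

\begin{lemma}\label{l:local}
Let $I$ be a dyadic interval, and let $f$ be bounded and supported in $I$, with $\int_I\Y(|f|)\le2|I|$. Then there is $g\in L^2(\R)$ such that
\[
\|\rho_Ig\|_2\lesssim Z|I|^{\frac12},\qquad\|\T_m(f-g)\|_{L^1(\R\setminus2I)}\lesssim Z|I| .
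\]
\end{lemma}

\begin{proof}
After a dyadic dilation and a translation, $I=[-\frac12,\frac12)$. Put $\varrho(\xi)=1+\dist(\xi,\Xi)$. If $|\phi|\le|f|$, then every modulation of $\phi$, translated to $[0,1]$, has norm at most $2$ in $X$. Hence
\[
\sum_{k\in\lfloor\Xi\rfloor}|\widehat\phi(k+\theta)|^2\le4Z^2,\qquad\theta\in\R .
\]
Integrate this against $(1+|\theta|)^{-2}\dd\theta$, and note that $\sum_{k\in\lfloor\Xi\rfloor}(1+|\xi-k|)^{-2}\ge\frac14\varrho(\xi)^{-2}$. We obtain $\|\widehat\phi/\varrho\|_2\lesssim Z$. By Plancherel's theorem,
\begin{equation}\label{e:restr}
\|\T_\tau\phi\|_2\lesssim Z\qquad\text{whenever }|\tau|\lesssim1/\varrho\text{ and }|\phi|\le|f| .
\end{equation}
For a bounded Lipschitz symbol $\tau$, differentiation of $\tau\widehat\phi$ gives
\begin{equation}\label{e:comm}
x\,\T_\tau\phi=\T_\tau(x\phi)+\frac i{2\pi}\T_{\tau'}\phi .
\end{equation}

Let $\psi(\xi)=\min\big(1,(2-\dist(\xi,\Xi))_+\big)$ and $g=\T_\psi f$. Since $|\psi|+|\psi'|\lesssim1/\varrho$, the first estimate follows from \eqref{e:restr} and \eqref{e:comm}.

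Next, $\T_m(f-g)=\T_\tau f$ with $\tau=m(1-\psi)$. This symbol vanishes where $\dist(\xi,\Xi)\le1$. It is Lipschitz, with $|\tau|\le1$ and $|\tau'|\lesssim1/\varrho$. Iterating \eqref{e:comm},
\[
\T_\tau f=x^{-n}\T_\tau(x^nf)+\frac i{2\pi}\sum_{k=0}^{n-1}x^{-k-1}\T_{\tau'}(x^kf).
\]
We have $|x^kf|\le2^{-k}|f|$. By Cauchy--Schwarz and \eqref{e:restr}, the norm of the right side in $L^1(|x|\ge1)$ is $O(2^{-n}\|f\|_2+Z)$. Letting $n\to\infty$ gives the second estimate.
\end{proof}

\subsection{Proof of \eqref{e:upper}}
Let $f\in L_0^\infty(\R)$ and $\Phi=\int\Y(|f|)$. Let $\mathcal I$ be the family of maximal dyadic intervals with $\int_I\Y(|f|)>|I|$. Then $\sum_{\mathcal I}|I|\le\Phi$, and each $f_I=f\ind_I$ satisfies the hypothesis of Lemma \ref{l:local}. Let $g_I$ be the function given by that lemma. The remainder $f_0=f-\sum f_I$ satisfies $|f_0|\le1$ almost everywhere, so $\|f_0\|_2^2\le\Phi/\kappa$.

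Let $\mathrm M$ be the Hardy--Littlewood maximal operator. For $\varphi\in L^2(\R)$,
\[
|\langle g_I,\varphi\rangle|\le\|\rho_Ig_I\|_2\|\varphi/\rho_I\|_2\lesssim Z\int_I\big(\mathrm M|\varphi|^2\big)^{\frac12}.
\]
Kolmogorov's inequality gives $\int_U(\mathrm M|\varphi|^2)^{1/2}\lesssim|U|^{1/2}\|\varphi\|_2$ for measurable $U$. Hence
\[
\Big\|\sum_{I\in\mathcal I'}g_I\Big\|_2^2\lesssim Z^2\sum_{I\in\mathcal I'}|I|
\]
for every finite $\mathcal I'\subset\mathcal I$. So $g=\sum_{\mathcal I}g_I$ converges in $L^2$, and $\|g\|_2^2\lesssim Z^2\Phi$. Now write
\[
\T_mf=\T_m(f_0+g)+\sum_{I\in\mathcal I}\T_m(f_I-g_I).
\]
Discard the set $\bigcup2I$, which has measure at most $2\Phi$. Apply Chebyshev's inequality in $L^2$ to the first term and in $L^1$ to the second. For every $s>0$ we get
\[
|\{|\T_mf|>s\}|\lesssim\Big(1+\frac{\kappa^{-1}+Z^2}{s^2}+\frac Zs\Big)\Phi .
\]
Note that $\kappa\le1$. Taking $s=1$ and replacing $f$ by $f/\lambda$ gives the second bound in \eqref{e:upper}. Taking $s=Z$ and using convexity, we find an absolute constant $C\ge1$ with
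\[
|\{|\T_mf|>Z\}|\le C\kappa^{-1}\Phi\le\int\Y(C\kappa^{-1}|f|).
\]
Replacing $f$ by $\kappa f/(C\lambda)$ gives the first bound.\qed

\subsection{Proof of \eqref{e:lower}}
Assume that $A=\sup_m\{\T_m\}_X$ is finite. Let $\K\subset\lfloor\Xi\rfloor$ be finite, and let $f$ be bounded and supported in $[0,1]$, with $\int\Y(|f|)\le1$. By dilation invariance and truncation of $f$, it suffices to show that
\[
S\coloneqq\Big(\sum_{k\in\K}|\widehat f(k)|^2\Big)^{\frac12}\lesssim A .
\]
We may assume $S>0$. Fix $\phi\in C_c^\infty(\R)$ equal to $1$ on $[-13,13]$. For independent random signs $\varepsilon_k$, let
\[
m(\xi)=\sum_{k\in\K}\varepsilon_k\widehat\phi(\xi-k).
\]
The function $\widehat\phi$ is Schwartz, and $\dist(\xi,\Xi)\le1+|\xi-k|$ for $k\in\K$. Hence $\|m\|_{\HM(\Xi)}\le C_D$. For $x\in[0,13]$,
\[
\T_mf(x)=\sum_{k\in\K}\varepsilon_k\int\phi(x-y)e(k(x-y))f(y)\dd y=\sum_{k\in\K}\varepsilon_k\widehat f(k)e(kx).
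\]
The modulus of this sum has second moment $S^2$ and fourth moment at most $3S^4$. By the Paley--Zygmund inequality, it exceeds $S/\sqrt2$ with probability at least $\frac1{12}$. So for some choice of signs
\[
|\{|\T_mf|>S/\sqrt2\}|\ge\tfrac{13}{12}.
\]
On the other hand $|\{|\T_mf|>C_DA\}|\le1$. Therefore $S\le\sqrt2\,C_DA$.\qed

\section{Proof of Theorem \ref{t:main}}\label{s:main}

We use the following part of \cite[Theorem 1.1]{SS}. If $\Xi$ has $\LP(p)$, then every $m\in C^1(\R\setminus\Xi)$ for which $m$ and $\dist(\cdot,\Xi)\,m'$ are bounded is a Fourier multiplier of $L^p(\R)$.

\begin{proof}[Proof of Theorem \ref{t:main}]
$1\Rightarrow2$. This is Theorem \ref{t:quant}.

$2\Rightarrow3$. Apply Theorem \ref{t:mod} with $\Y_X(t)=t^p$ and $\kappa=1$. The operators $\T_m$ are uniformly of weak type $(p,p)$ for each $1<p\le2$. Marcinkiewicz interpolation and duality give 3.

$3\Rightarrow4$. The symbols $\sum_\omega\pm\ind_\omega$ have norm $1$ in $\HM(\Xi)$. Khintchine's inequality therefore gives $\|\mathrm H_\Xi f\|_p\lesssim\|f\|_p$ for all $1<p<\infty$. The reverse inequality follows by duality from $|\langle f,g\rangle|\le\int\mathrm H_\Xi f\,\mathrm H_\Xi g$, which holds because $\Xi$ is null.

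$4\Rightarrow5$. This is immediate.

$5\Rightarrow6$. By the result just quoted and duality, there is $1<p<2$ such that every $m\in\HM(\Xi)$ is an $L^p$ multiplier. Both $\HM(\Xi)$ and the space of $L^p$ multipliers are Banach spaces that embed continuously in $L^\infty(\R)$. The closed graph theorem gives $\sup_m\|\T_m\|_{L^p\to L^p}<\infty$, so 6 holds with $X=L^p$.

$6\Rightarrow7$. This follows from \eqref{e:twonorms} and \eqref{e:lower}.

$7\Rightarrow1$. Let $Z=\ZZ^\star(X,\Xi)$. Since $\Y_X$ is convex and $o(t^2)$ at infinity, there is $B>0$ with
\[
\Y_X(t)\le\frac{t^2}{8Z^2}+Bt,\qquad t\ge0 .
\]
Let $F$ be a trigonometric polynomial with spectrum in some $\lfloor2^n\Xi\rfloor$ and $\|F\|_2=1$. Then $\|F\|_X\ge1/Z$, so
\[
1<\int_0^1\Y_X(2Z|F|)\le\tfrac12+2BZ\|F\|_1 .
\]
Thus $\|F\|_1\ge1/(4BZ)$. Choose $k$ with $(23/24)^k<1/(4BZ)$. Lemma \ref{l:cube} shows that $\cd^\star(\Xi)<3^k$.
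\end{proof}

\begin{remark}\label{r:krol}
As an example of the criterion, suppose that for some $B$
\[
\sum_{\omega\in\Omega_\Xi,\ |\omega|\le\delta}|\omega|\le B\delta,\qquad\delta>0 .
\]
This condition is invariant under dilations, and it holds for the partitions in \cite[Theorem 1.3]{Kr}. Suppose that $\lfloor\Xi\rfloor$ contains a $k$-cube satisfying \eqref{e:lac}, with base point $x$ and $k\ge2$.

For the $2^{k-2}$ points $y\in x+\{0,T_3\}+\dots+\{0,T_k\}$, the intervals $[y,y+T_2+1]$ are disjoint. Each of them contains two points of $\Xi$ at distance at least $T_2-1$. Since $\Xi$ is null, the complementary intervals between these pairs of points have total length at least $2^{k-2}(T_2-1)$, and each has length at most $T_2+1$. As $T_2\ge3$, we get $2^k\le8B$.

Hence $\cd^\star(\Xi)<\infty$ by Lemma \ref{l:cube}. Theorem \ref{t:main} then recovers the unweighted Littlewood--Paley inequalities of Kr\'ol.
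\end{remark}

\end{document}
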